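# The sharp threshold for detecting a trail in a maze

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unknown directed path of length $n$ in the planar lattice carries independent $N(\mu,1)$ observations, and all other vertices carry $N(0,1)$ noise. Arias-Castro, Candès, Helgason and Zeitouni asked for the order of the smallest $\mu$ at which such a path can be detected in the minimax sense. We prove that there is a sharp threshold at
$$\mu^2=\frac{9}{8\log n\,\log\log n},$$
whether or not the starting point is known. This improves the order of both the known upper bound and the known lower bound. The optimal test sums likelihood ratios built from nonanticipating estimates, following Lorden and Pollak.

## 1. Problem and results

Let $\mathbb L=\{(t,x)\in\mathbb Z^2:t+x\text{ even}\}$. A *trail* is a subset $\{(t,f(t))\}$ of $\mathbb L$, where $t$ runs over $n$ consecutive integers and $|f(t+1)-f(t)|=1$. Fix a nonempty set $O_n\subset\mathbb L$ with $\log|O_n|\le(\log n)^{O(1)}$. A trail is *admissible* if it starts in $O_n$.

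We observe independent variables $X_u$ at all vertices of admissible trails. Under $P_0$ they are $N(0,1)$. Under $P_f$ the mean is raised to $\mu>0$ on the trail $f$. The minimax risk, over possibly randomized tests, is
$$\mathcal R_n(\mu)=\inf_{\text{tests}}\Big[P_0(\text{reject})+\max_{f\text{ admissible}}P_f(\text{accept})\Big].$$

**Previous results.** For a known starting point, Arias-Castro, Candès, Helgason and Zeitouni [1, Theorem 1.1] proved that
$$\mathcal R_n\to0\ \text{ if }\ \mu\sqrt{\log n}\to\infty,\qquad 
\mathcal R_n\to1\ \text{ if }\ \mu\log n\sqrt{\log\log n}\to0 .$$
They posed the true rate as an open problem [1, §7.1]. Chatterjee and Zeitouni [4, Theorem 1.1] showed that $\mu\ge C/\sqrt{\log n}$ suffices, even with order $n$ possible starting points. I know of no later improvement of either bound. The lower bound uses the unpredictable paths of [2, 5], whose predictability profile is essentially optimal [6].

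**New results.** Write
$$L=\log n,\qquad \kappa_n=\frac9{8L\log L}.$$

**Theorem 1.** Fix $\delta\in(0,1)$.

- (a) If $\mu^2\ge(1+\delta)\kappa_n$, then $\mathcal R_n(\mu)\to0$.
- (b) If $\mu^2\le(1-\delta)\kappa_n$, then $\mathcal R_n(\mu)\to1$.

The test in (a) runs in time polynomial in $n$ and $|O_n|$. We also determine the best possible exponential intersection moment for planar directed paths.

**Theorem 2.** Given a law on trails from the origin, let $N$ be the number of common vertices of two independent samples. For fixed $c>0$, the infimum of $E e^{c\kappa_nN}$ over all such laws tends to $1$ if $c<1$, and to $\infty$ if $c>1$.

**Method.** Lorden and Pollak [8], building on Robbins and Siegmund [9], replace the unknown parameter in each factor of a likelihood ratio by an estimate computed from strictly earlier data. The product has null mean one however complicated the estimate is. It can therefore be summed over all candidate changepoints with no analysis of its null distribution.

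We apply this idea with the mean at each vertex as the parameter. Our estimate is a polynomial of growing degree. Polynomial statistics were used for this problem in [4], and for directed polymers in [3, 7].

Here is an informal explanation of the constant. Every trail has a piece, of some length $T$ and slope $v$, in which slopes over lag $Te^{-\ell}$ exceed $v$ by at most about $\ell/L$. They also average to $v$. Among densities with mean $0$ supported on $(-\infty,1]$, the least squared $L^2$ norm is $4/9$, attained by a triangle. Sites are spaced $2$ apart, so the unavoidable overlap is
$$2\int_1^L\frac{4L}{9\ell}\,d\ell=\frac1{\kappa_n}.$$

Section 2 proves Theorem 1(a). Sections 3 and 4 construct and analyze a matching prior, with separate notation. Throughout, $n$ is large.

## 2. The test

Adding independent noise and rescaling reduces $\mu$, so we may assume $\mu^2=(1+\delta)\kappa_n$. Fix $\varepsilon\in(0,1/10)$ with
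$$(1+\delta)\frac{1-2\varepsilon}{1+2\varepsilon}>1+\frac\delta2 .$$

### 2.1 Definition

A *candidate* consists of:

- an observed vertex $(t_0,x_0)$;
- a power of two $T\in[n^{\varepsilon/2},n]$;
- a slope $v\in\{0,1/T,\dots,1\}$ and a sign $\varsigma$.

The set $\mathcal C$ of candidates satisfies $\log|\mathcal C|\le L^{O(1)}$. For a candidate, put
$$g_1=T2^{-\lfloor L^{1-\varepsilon}\rfloor},\qquad g_2=T2^{-\lfloor L^{\varepsilon}\rfloor},\qquad a_g=(1+2\varepsilon)\frac{\log(T/g)}L .$$
Lags $g$ range over the integers in $[g_1,g_2)$. Note that $g_1\ge n^{\varepsilon/3}$ and $1/L\le a_g=o(1)$.

Let $\rho(z)=\frac29(z+2)\mathbf 1_{[-2,1]}(z)$, so that $\int\rho^2=4/9$. For $(g,x)\in\mathbb L$, define
$$K(g,x)=\frac{2}{ga_g}\,\rho\Big(\frac{\varsigma x/g-v}{a_g}\Big),$$
with $K=0$ at other lags. This kernel vanishes unless $|x|\le 2g$. Set
$$R=\sum_g\frac{8}{9ga_g}=\Big(\frac{1-2\varepsilon}{1+2\varepsilon}+o(1)\Big)\frac1{\kappa_n}.$$
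Riemann sums and the bound $\rho\le2/3$ give
$$\|K\|_2^2=(1+o(1))R,\qquad \sum_g\max_xK(g,x)\le\tfrac32R. \tag{1}$$

Let $\mathcal W$ be the set of observed vertices with $t_0\le t\le t_0+T$ and $|x-x_0|\le T$. Put $k=\lceil(\log L)^2\rceil$. For $u\in\mathcal W$, define
$$H_0(u)=1,\qquad H_i(u)=\sum_{u'\in\mathcal W}K(u-u')X_{u'}H_{i-1}(u'),\qquad \hat\theta_u=\frac{H_k(u)}{T\|K\|_2^k}.$$
The candidate's estimated likelihood ratio is
$$\Lambda=\prod_{u\in\mathcal W}\exp\big(\hat\theta_uX_u-\hat\theta_u^2/2\big).$$
**The test rejects when $\sum_{\mathcal C}\Lambda\ge n|\mathcal C|$.**

The estimate $\hat\theta_u$ uses only observations at times strictly before that of $u$. Hence $E_0\Lambda=1$, and the type I error is at most $1/n$. It remains to find, for each trail, one candidate with large $\Lambda$.

### 2.2 A steep piece of the trail

**Lemma 3.** For every admissible trail $f$ there is a candidate with the following properties. The function $\varphi(s)=\varsigma(f(t_0+s)-x_0)$ is defined for $0\le s\le T$, with $\varphi(0)=0$ and $\varphi(T)=vT$. For every lag $g$ and $0\le s\le T-g$,
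$$z_g(s):=\frac1{a_g}\Big(\frac{\varphi(s+g)-\varphi(s)}g-v\Big)\le1 .$$

*Proof.* Let $J=\lfloor\log_2(n-1)\rfloor$. Choose $\varsigma$ so that $\varsigma f$ has nonnegative slope over its first $2^J$ steps. Let $b_j$ be its largest slope over a dyadic subinterval of length $2^{J-j}$. Then $0\le b_0\le\dots\le b_J\le1$.

Choose $j$ maximizing $b_j-(1+\varepsilon)j/J$. The maximum is nonnegative, so $j\le J/(1+\varepsilon)$. Also $b_{j+i}\le b_j+(1+\varepsilon)i/J$. Take the candidate given by an interval attaining $b_j$, with $v=b_j$ and $T=2^{J-j}\ge n^{\varepsilon/2}$.

Given $g$, let $i$ be least with $T2^{-i}\le g/L^2$. An interval of length $g$ is tiled by dyadic intervals of length $T2^{-i}$, apart from a total length of at most $2g/L^2$. Its slope is therefore at most
$$v+\frac{1+\varepsilon}{J}\log_2\frac{2L^2T}{g}+\frac2{L^2}\le v+a_g ,$$
where we used $\log(T/g)\ge L^\varepsilon/2$. ∎

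Fix this candidate. Define a matrix on $\{0,\dots,T\}$ by $B(s,s+g)=\frac2{ga_g}\rho(z_g(s))$, with all other entries zero. This is the kernel $K$ restricted to the trail.

**Lemma 4.** We have
$$\Sigma_k:=\sum_{s_0<\dots<s_k}\ \prod_{i=1}^kB(s_{i-1},s_i)\ge T\big((1-o(1))R\big)^k .$$

*Proof.* Let $d_+$ and $d_-$ be the row and column sums of $B$, and let $\Sigma_1$ be its total mass.

*Step 1: total mass.* Telescoping gives $\sum_s z_g(s)=O(g/a_g)=o(T)$. Since $\rho(z)\ge\frac29(z+2)$ for $z\le1$, we obtain $\Sigma_1\ge(1-o(1))TR$. Put $\bar d=\Sigma_1/(T+1)$. By (1), $d_\pm\le2\bar d$.

*Step 2: row and column sums nearly agree.* We claim that
$$\sum_s|d_+(s)-d_-(s)|\le\eta\Sigma_1,\qquad\eta=L^{-\varepsilon/3}. \tag{2}$$
Define
$$E_g=\frac1T\sum_{s=0}^{T-g}e^{z_g(s)},\qquad V_g=\frac1T\sum_{s=g}^{T-g}\big(e^{z_g(s)/2}-e^{z_g(s-g)/2}\big)^2 .$$
Both lie in $[0,e]$. We have
$$\tfrac12\big(z_g(s-g)+z_g(s)\big)=(a_{2g}/a_g)\,z_{2g}(s-g),$$
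and $|e^{cz}-e^z|\le C(1-c)$ for $z\le1$ and $\frac12\le c\le1$. Expanding the square gives, for $2g<g_2$,
$$V_g\le2E_g-2E_{2g}+C/\log(T/g).$$

Also $|z_{g+1}(s)-z_g(s)|\le CL/g$, so $|E_{g+1}-E_g|\le CL/g$. Consequently
$$\frac{E_{2g}}g\ge \frac{E_{2g}}{2g}+\frac{E_{2g+1}}{2g+1}-\frac{CL}{g^2}.$$
The sum over $g$ now telescopes, and $\sum_gV_g/g\le C\log L$.

On $z\le1$, the function $\rho(z)$ is Lipschitz in $e^{z/2}$. Treat separately the $s$ within $g_2$ of an endpoint, and apply Cauchy–Schwarz to the rest. The left side of (2) is then at most
$$Cg_2R+CT\Big(\sum_g\frac{V_g}g\Big)^{1/2}\Big(\sum_g\frac1{ga_g^2}\Big)^{1/2}\le CTL^{1-\varepsilon/2}\sqrt{\log L}.$$
This proves (2).

*Step 3: chains.* Run a Markov chain $(s_i)$ with initial law $\pi=d_+/\Sigma_1$ and transition probabilities $B(s,t)/d_+(s)$. It stays put where $d_+=0$. After one step its law is $d_-/\Sigma_1$. By (2), the law of $s_i$ is therefore within $i\eta$ of $\pi$ in $\ell^1$.

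With $y=d_+/\bar d\le2$, we have
$$\Sigma_k=\Sigma_1\bar d^{\,k-1}\,E\prod_{i=1}^{k-1}y(s_i).$$
Since $\pi(s)=y(s)/(T+1)$, we have $\pi(y<\eta)\le\eta$. Convexity of $y\log y$ gives $E_\pi\log y\ge0$.

Thus the event that every $y(s_i)$ in the product is at least $\eta$ has probability at least $1-k^2\eta$. The variable $\sum_{i=1}^{k-1}\log\max(y(s_i),\eta)$ is at most $k$ and has mean at least $-k^2\eta\log(1/\eta)$. Its conditional mean on that event is therefore at least $-o(1)$. Jensen's inequality shows that the expected product is at least $1-o(1)$. ∎

### 2.3 Proof of Theorem 1(a)

Under $P_f$, write $X_u=\zeta_u+\mu\mathbf 1_{u\in f}$. Then
$$\log\Lambda=\mu\sum_{u\in f\cap\mathcal W}\hat\theta_u+\sum_{u\in\mathcal W}\hat\theta_u\zeta_u-\frac12\sum_{u\in\mathcal W}\hat\theta_u^2. \tag{3}$$
By nonanticipation, the variables $\zeta_uH_i(u)$ are orthogonal for distinct $u$. Induction on $i$ and (1) give
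$$E_0H_k(u)^2\le\|K\|_2^{2k},\qquad E_fH_k(u)^2\le\big(\|K\|_2+\tfrac32\mu R\big)^{2k}\le L^{4k}.$$

The variable $H_k(u)$ uses only data within $kg_2$ of $u$ in time and $2kg_2$ in space. It therefore has its null law at all but $O(Tkg_2)$ vertices. Since $kL^{4k}g_2/T\to0$ and $|\mathcal W|=O(T^2)$, we get $E_f\sum_u\hat\theta_u^2=O(1)$. So the last two terms of (3) are bounded in probability.

By the same finite range of dependence, the first term of (3) has variance $O(kL^{4k}g_2/T)=o(1)$. By Lemma 4, its mean is
$$\frac{\mu^{k+1}\Sigma_k}{T\|K\|_2^k}\ge\mu\big((1-o(1))\mu\sqrt R\big)^k\ge\mu(1+\delta/3)^{k/2}.$$
This exceeds every fixed power of $L$. Hence $\Lambda\ge n|\mathcal C|$ with probability tending to one, uniformly in $f$. ∎

## 3. A least favorable prior

Fix $\delta\in(0,1)$ and put $\lambda=(1-\delta)\kappa_n$. We construct a law on trails from the origin for which
$$E(1+\lambda)^N\to1. \tag{4}$$
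The velocity of the trail is generated by a martingale that runs from coarse scales to fine scales.

Choose $\varepsilon\le1/100$, with $1/\varepsilon$ an integer, such that
$$(1+10\varepsilon)(1+20\varepsilon)(1-\delta)<1-\delta/2. \tag{5}$$
Let $A$ be a multiple of $1/\varepsilon$, sufficiently large in terms of $\varepsilon$. Constants $C$ may depend on $\delta,\varepsilon,A$. All $o(1)$ terms are uniform in the levels and histories that appear. Put
$$D=\lceil16\log L\rceil,\qquad D_0=\lceil\sqrt{\log L}\,\rceil,\qquad m=\lceil L\rceil+D+1 .$$
Variables denoted $U$, with any indices, are independent and uniform on $[-1,1]$.

### 3.1 A martingale with triangular marginals

Let $\xi$ be the Markov chain with $\xi_0=0$ and transition probabilities
$$p(x,x+1)=\frac{x+1}{x+3},\qquad p(x,y)=\frac{4(y+1)}{(x+1)(x+2)(x+3)}\quad(0\le y\le x).$$
From any state $x$, the increment has mean $1/3$ and second moment at most $1+2x$. Hence $M_i=i-3\xi_i$ is a martingale, and $-2i\le M_i\le i$.

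Induction gives
$$P(\xi_i=y)=\frac{2(i+1-y)}{(i+1)(i+2)}\qquad(0\le y\le i).$$
The induction step is the following identity with $\ell=i+1$, obtained by summing by parts twice:
$$\sum_{x=y}^{\ell-1}\frac{2(\ell-x)}{(x+1)(x+2)(x+3)}=\frac{(\ell-y)(\ell+1-y)}{(y+1)(y+2)(\ell+2)}.$$
In particular, $\sum_yP(\xi_i=y)^2\le4/(3i)$ for $i\ge1$.

The values on $3\mathbb Z$ of the density of $w(U-U')$ sum to at most $\frac13+\frac1{2w}$. By Cauchy–Schwarz,
$$\big\|\text{density of }M_i+wU\big\|_2^2\le\frac4{9i}\Big(1+\frac3{2w}\Big). \tag{6}$$

### 3.2 A martingale between two barriers

Put $b_j=\varepsilon m+(1+\varepsilon)j$ and $x_*=\lfloor\varepsilon m/(A+2)\rfloor$. We define $(Y_j)_{j\ge0}$ in consecutive *epochs*, starting from $Y_0=0$.

An epoch starting at time $\tau$ has *size*
$$x=\min\big(x_*,\lfloor b_\tau-|Y_\tau|\rfloor\big).$$
Let $\varsigma$ be the sign of $Y_\tau$, with $\varsigma=1$ at zero. During the epoch,
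$$Y_{\tau+i}=Y_\tau+\varsigma(M_i+K_i).$$
Here $M$ is a fresh copy of the martingale above. The process $K$ is an independent walk from $0$ with independent centered uniform steps. Their half-width is $\varepsilon\sqrt x$ for the first $x$ steps, and $\varepsilon\sqrt{x/A}$ afterwards.

The epoch ends when $|K_i|>x/4$ or $i=Ax$. It is *complete* if $|K_i|\le x/4$ for all $i\le Ax$. Its *potential* is
$$\Phi=\log\frac{x_*}x+\frac{2m-\tau}{x_*}\log A .$$

Realize $Y$ from i.i.d. *seeds* $\omega_1,\omega_2,\dots$, where $\omega_j$ supplies the randomness of step $j$. A *history* of length $j$ is a value of $(\omega_1,\dots,\omega_j)$, and $\mathcal F_j$ is the corresponding σ-field. Let $x(j)$ and $\Phi(j)$ refer to the last epoch starting at or before $j$.

**Lemma 5.** The process $Y$ is a well-defined martingale with $|Y_j|\le b_j-1$. Moreover:

- (a) Given the past at its start, an epoch is complete with probability at least $1-\varepsilon$.
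- (b) From one epoch to the next, the potential increases by at most $\log 3$. After a complete epoch it decreases by at least $\log(\varepsilon A)$.
- (c) For all $j,j'$, we have $x(j')\le C(1+|j-j'|)^2x(j)$ and $E[(Y_{j+1}-Y_j)^2\mid\mathcal F_j]\le Cx(j)$.

*Proof.* Within an epoch, including its last step, $|K_i|\le x/2$. The distances to the two barriers satisfy
$$b_{\tau+i}-\varsigma Y_{\tau+i}\ge x+\varepsilon i-K_i\ge\max(x/2,1),$$
$$b_{\tau+i}+\varsigma Y_{\tau+i}\ge\varepsilon m-(A+1)x\ge x_* .$$
For $x=1$, the first line uses $K_i\le\varepsilon i$. Thus all sizes are positive and the barriers are respected.

The next size $x'$ satisfies $x/3\le x'\le6Ax$. After a complete epoch, $x'\ge\min(x_*,\varepsilon Ax)$. This gives (b): if the minimum is $x_*$, then $x'\ge x$ and the duration $Ax$ is at least $x_*$.

Since $\operatorname{Var}K_{Ax}\le\frac23\varepsilon^2x^2$, Kolmogorov's inequality gives (a).

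The first bound in (c) is clear when $j$ and $j'$ lie in equal or consecutive epochs. Otherwise an epoch adjacent to that of $j'$ lies between them. An epoch of size $x$ lasts at least $\sqrt x$ steps, so that epoch has size at most $|j-j'|^2$. Hence $x(j')\le6A|j-j'|^2$. The second bound follows from $\xi_i\le Ax$. ∎

The first epoch has $\Phi\le C$. Every epoch starting by time $2m$ has $0\le\Phi\le\log L+C$. By (c),
$$\Phi(j')\le\Phi(j)+o(\log L)\qquad(j\le j'\le j+D+1). \tag{7}$$

### 3.3 The random trail

Let $\Pi_1\subset\dots\subset\Pi_m$ be Poisson processes on $\mathbb R$, each obtained from the previous one by adding independent points. Their intensities are
$$\rho_j=0\quad(j\le D),\qquad \rho_j=e^{j-D-1}/n\quad(j>D).$$
Points of $\Pi_j$ are *marks of level $j$*. The components of $\mathbb R\setminus\Pi_j$ are *$j$-blocks*.

For each level $j$, give every $j$-block an independent seed. The blocks containing a point $t$ then supply a history, and hence values $Y_j(t)$ for $j\le m$.

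We add two smoothing fields, in the spirit of Häggström and Mossel [5]. Let $I_j(t)$ be the $j$-block containing $t$, and set
$$W(t)=\varepsilon\sum_{\ell\ge0}\ \sum_{1\le j\le m,\ 2^\ell\mid j}2^{0.9\ell}\,U_{\ell,j,I_j(t)},\qquad Z(t)=\varepsilon\sum_{I\ni t}U_I .$$
The last sum is over half-open dyadic intervals with length in $[1,n]$.

We have $|W|\le15\varepsilon m$ and $|Z|\le2\varepsilon m$. So $V=Y_m+W+Z$ satisfies $|V|\le v_*:=(1+20\varepsilon)m$. Define
$$F(t)=\frac12\int_0^t\Big(1+\frac{V(s)}{v_*}\Big)ds,\qquad S_t=2\lfloor F(t)\rfloor-t\quad(0\le t<n).$$
Since $0\le F'\le1$, this is a trail from the origin. Its law is our prior.

## 4. The second moment

For an independent copy $S'$,
$$E(1+\lambda)^{N-1}=\sum_{k\ge0}\lambda^k\sum_{0=t_0<t_1<\dots<t_k<n}P(S_{t_i}=S'_{t_i}\text{ for all }i).$$
Let $g_i=t_i-t_{i-1}$, and let $B_i$ be the average of $V$ over $(t_{i-1},t_i)$. By Cauchy–Schwarz on unit cubes, each probability is at most the squared $L^2$ norm of the density of $(F(t_i))_{i=1}^k$. A linear change of variables gives
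$$E(1+\lambda)^{N-1}\le\sum_{k\ge0}\theta^k\sum_{t_1<\dots<t_k}\frac{\|\text{density of }(B_i)\|_2^2}{g_1\cdots g_k},\qquad\theta=2v_*\lambda. \tag{8}$$
Note that $\theta=O(1/\log L)$.

### 4.1 Gaps

A *gap* $\gamma$ is an interval of integer length $g\in[1,n]$ together with its marks, taken up to translation. Its *depth* $d$ is the least level at which it has a mark, or $m+1$ if it has none.

The marks of level $j$ cut the gap into pieces. Let $\chi_j\le1$ be the sum of the squares of their relative lengths. Define
$$\eta(\gamma)=4v_*\sqrt{\chi_{d+D}}\,\mathbf 1_{d+D<m}+2\varepsilon\sum_{d+D_0/2\le j\le m}(j-d)\sqrt{\chi_j},$$
$$\Xi(\gamma)=1+\sum_{j=d}^m(1+j-d)^2\chi_j .$$

Let $P_g$ be the law of a gap of length $g$. Put
$$\nu=\sum_{g=1}^n\frac{P_g}g,\qquad\tilde\nu=(1+4\eta/\varepsilon)^2\,\nu .$$
A subscript $d$ denotes restriction to gaps of depth $d$.

**Lemma 6.** Uniformly in $d$, the measure $\tilde\nu_d$ has mass at most $1+o(1)$, and $\int\Xi\,d\tilde\nu_d\le C$.

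*Proof.* For $D+1<d\le m$, the mass of $\nu_d$ is at most
$$\sum_{g\ge1}\frac{e^{-g\rho_{d-1}}-e^{-g\rho_d}}g=\log\frac{1-e^{-\rho_d}}{1-e^{-\rho_{d-1}}}\le1 .$$
It is also at most $1$ for $d=D+1$ and $d=m+1$, because $\rho_{D+1}=1/n$ and $\rho_m\ge1$.

The quantity $\chi_j$ is the probability that two uniform points of the gap lie in the same piece. For $j>d$, its mean given $\Pi_d$ is therefore at most
$$\min\Big(1,\frac{2}{g(\rho_j-\rho_d)}\Big)\le2(g\rho_j)^{-1/2}.$$
Also $P_g(\text{depth}=d)\le2g\rho_de^{-g\rho_d/e}$. Summing over $g$ gives
$$\int\chi_j^2\,d\nu_d\le\int\chi_j\,d\nu_d\le Ce^{-(j-d)/2}.$$
By the triangle inequality,
$$\|\eta\|_{L^4(\nu_d)}\le CLe^{-D/8}+o(1)=o(1),\qquad\|\Xi\|_{L^2(\nu_d)}\le C.$$
Both claims follow by Cauchy–Schwarz. ∎

Let $\bar Y$ be the average of $Y_m(t)$ over the gap, with one modification. If $d+D<m$, replace $Y_m(t)$ by $Y_{d+D}(t)$ on the two end pieces at level $d+D$.

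The gap lies in a single $(d-1)$-block. Martingale increments belonging to different blocks or levels are orthogonal. So, for a fixed gap and given the history of that block, Lemma 5(c) yields
$$E[(\bar Y-Y_{d-1})^2\mid\mathcal F_{d-1}]\le C\,x(d-1)\,\Xi(\gamma). \tag{9}$$

### 4.2 Reduction to a sum over trees

Fix a *base* $d\ge0$. Lay gaps $\gamma_1,\dots,\gamma_k$, with depths $d_i>d+D$, end to end. Arrange them in a binary tree. The root is the leftmost gap of least depth, and its two subtrees are formed recursively from the gaps on either side.

Let $\Delta_i\ge0$ be $d_i$ minus the depth of the parent of $i$. For the root, let $\Delta_i=d_i-d$.

Set $w(\Delta)=0$ for $\Delta<D_0$. Otherwise set $w(\Delta)=\varepsilon2^{0.9\ell}$, where $\Delta/4<2^\ell\le\Delta/2$. In that case
$$\varepsilon\Delta^{0.9}/4\le w(\Delta)\le\varepsilon\Delta/2 .$$

Every interval with integer endpoints and length $g_i$ contains a dyadic interval of length $2^{\lfloor\log_2((g_i+1)/2)\rfloor}$. Let $\sigma_i$ be $\varepsilon/g_i$ times this length, so that $\sigma_i\ge\varepsilon/4$. Define
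$$\tilde B_i=\bar Y_i+\sum_{p\succeq i}w(\Delta_p)U_p+(\sigma_i+\eta(\gamma_i))U_i' , \tag{10}$$
where $p\succeq i$ means that $p$ is $i$ or an ancestor of $i$.

All these gaps share one history $h$ of length $d+D$. Let $Q(\gamma_1,\dots,\gamma_k;d,h)$ be the squared $L^2$ norm of the density of $(\tilde B_i)$ given $h$. Put
$$\mathcal Z(d,h)=1+\sum_{k\ge1}\theta^k\int_{\text{all }d_i>d+D}Q\,d\tilde\nu^{\otimes k}.$$
If $d+D>m$, there are no such gaps. In that case $\mathcal Z=1$, and we take $h$ to have length $m$.

**Lemma 7.** We have $E(1+\lambda)^{N-1}\le E\,\mathcal Z(0,h)$, where $h$ is a random history of length $D$.

*Proof.* Fix a term of (8). By convexity, conditioning can only increase the expected squared norm of a density. Condition on the marks and on $h$, and form the tree with base $0$.

For each $i$, let $U_i'$ be the variable of $Z$ attached to a dyadic subinterval as above. It affects only $B_i$, with coefficient $\sigma_i$.

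If $\Delta_i\ge D_0$, take $\ell$ as in the definition of $w(\Delta_i)$. Let $j_i$ be the multiple of $2^\ell$ in $[d_i-2^\ell,d_i-1]$. All gaps in the subtree of $i$ lie in one $j_i$-block. Let $U_i$ be the variable of $W$ indexed by $\ell$, $j_i$ and that block.

At most two gaps border this subtree. Each such gap $i'$ is an ancestor of $i$, so
$$j_i-d_{i'}\ge\Delta_i/2\ge D_0/2 .$$
The block therefore ends inside these bordering gaps. In particular, the block determines $i$, and the $U_i$ are distinct variables.

The variable $U_i$ has coefficient $w(\Delta_i)$ throughout the subtree of $i$. In a bordering gap $i'$, its coefficient is at most $\varepsilon(j_i-d_{i'})\sqrt{\chi_{j_i}(\gamma_{i'})}$. Elsewhere its coefficient is zero. Each gap receives at most two bordering contributions per level.

Condition also on all unselected variables of $W$ and $Z$. The bordering contributions and the modification in $\bar Y_i$ account for the two terms of $\eta$. Hence, up to additive constants,
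$$B_i=\bar Y_i+\sum_{p\succeq i}w(\Delta_p)U_p+\mathrm{err}_i+\sigma_iU_i',\qquad|\mathrm{err}_i|\le\eta(\gamma_i),$$
and the errors do not involve any $U'$.

If $|z|\le\eta$, the density of $z+\sigma U'$ is pointwise at most $1+\eta/\sigma$ times the density of $(\sigma+\eta)U'$. So, after a translation, the density of $(B_i)$ is at most $\prod_i(1+4\eta(\gamma_i)/\varepsilon)$ times that of $(\tilde B_i)$.

Marks in different gaps are independent. Substituting into (8) and summing over all $g_i\le n$ proves the lemma. ∎

### 4.3 The contribution of one gap

Fix $\alpha\in(0,\delta/4)$ and define
$$\beta=\tfrac49(1+10\varepsilon)\theta,\qquad G(\Phi)=\frac1{1-\alpha-\beta\Phi}.$$
By (5), $1\le G\le4/\delta$ on $[0,\log L+C]$. Changing $\Phi$ by $o(\log L)$ changes $G$ by $o(1)$. For each fixed $z$,
$$G(\Phi)-G(\Phi-z)=(1+o(1))\,\beta z\,G(\Phi)^2. \tag{11}$$
For a history $h$ of length $j$, write $G(h)=G(\Phi(j))$.

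Let $\psi_w$ be the uniform density on $[-w,w]$. For a gap of depth $j+1$, let $h^-$ and $h^+$ be the histories of its endpoints, of length $\min(j+1+D,m)$.

**Lemma 8.** Let $h$ have length $s=d+D\le m$, and put $w_j=w(j+1-d)$. Then
$$\mathcal S:=\theta\sum_{j=s}^m\int\Big\|E\Big[\sqrt{G(h^-)G(h^+)}\,\psi_{w_j}(\cdot-\bar Y)\,\Big|\,h\Big]\Big\|_2^2\,d\tilde\nu_{j+1}$$
satisfies
$$\mathcal S\le G(h)-\frac1{1-\alpha}+o(1).$$

*Proof.* All expectations are conditional on $h$. The history of the $j$-block containing a gap of depth $j+1$ is that of an ordinary run of $Y$.

Number the epoch in progress at time $s$ as $0$. Set $\tau_0=s$, and let $\tau_1<\tau_2<\cdots$ be the starting times of the later epochs. Let $G_r$ be $G$ evaluated at the potential of epoch $r$.

*Step 1: separating the epochs.* For fixed $j$ and $\gamma$, put $\mathcal E_r=\{\tau_r\le j<\tau_{r+1}\}$ and
$$\pi_r=P(\mathcal E_r\mid\mathcal F_{\tau_r}),\qquad q_r(y)=E[\mathbf 1_{\mathcal E_r}\psi_{w_j}(y-\bar Y)\mid\mathcal F_{\tau_r}].$$
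Both vanish when $\tau_r>j$. By (7), $G(h^\pm)\le(1+o(1))G_r$ on $\mathcal E_r$.

Since $\sum_rE\pi_r=1$, Cauchy–Schwarz gives
$$\Big(\sum_rE[G_rq_r(y)]\Big)^2\le\sum_rE\big[G_r^2q_r(y)^2/\pi_r\big],$$
with $0/0=0$. Therefore
$$\mathcal S\le(1+o(1))\,\theta\sum_rE[G_r^2c_r],\qquad c_r=\sum_{j=\tau_r}^m\int\frac{\|q_r\|_2^2}{\pi_r}\,d\tilde\nu_{j+1}. \tag{12}$$

Let $x$ be the size of epoch $r$. Write $i=j-\tau_r$ and $w=w_j$. Only $i<Ax$ contributes to $c_r$, and $w\ge\frac\varepsilon4(D+i)^{0.9}$.

*Step 2: a bound using $K$.* A sum of $i\ge1$ independent uniform variables of half-width at least $b$ has density at most $C_0/(b\sqrt i)$, with $C_0$ absolute. For $i\ge2$ this follows from Fourier inversion and Hölder's inequality, and for $i=1$ it is immediate.

The increment of $K$ over the next $i$ steps thus has density bounded by some $f_i\le C/\sqrt{xi}$. If $r\ge1$ and $i\le x$, we may take $f_i=C_0/(\varepsilon\sqrt{xi})$. This increment is independent of that of $M$.

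Split according to whether $|\bar Y-Y_j|\le z$, where $z=\sqrt x\,i^{1/6}$. Using (9),
$$\frac{\|q_r\|_2^2}{\pi_r}\le\|q_r\|_\infty\le\Big(1+\frac zw\Big)f_i+\frac{Cx\Xi}{wz^2}\le f_i+\frac{C\,\Xi}{i^{1/3}(D+i)^{0.9}}.$$
By Lemma 6, the last term contributes $o(1)$ in total, since $D\to\infty$. The term $i=0$ is also $o(1)$, because $\|q_r\|_\infty\le1/(2w)$.

Hence $c_0\le C$. For $r\ge1$, the terms with $i\le x$ contribute at most $2C_0/\varepsilon+o(1)$. This bound does not grow with $A$.

*Step 3: a bound using $M$.* Let $r\ge1$ and $x<i<Ax$. Then $\pi_r\ge1-\varepsilon$ by Lemma 5(a).

On the event $|\bar Y-Y_j|\le\varepsilon w$, we have
$$\psi_w(\cdot-\bar Y)\le(1+\varepsilon)\psi_{(1+\varepsilon)w}(\cdot-Y_j).$$
Thus $q_r\le(1+\varepsilon)q'+q''$. Here $q'$ is the conditional density of $Y_{\tau_r}+\varsigma(M_i+K_i)+(1+\varepsilon)wU$, and $q''$ is the contribution of the complementary event. By (6) and (9),
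$$\|q'\|_2^2\le\frac{4+o(1)}{9i},\qquad\|q''\|_2^2\le\frac{Cx\Xi}{w^3}\le\frac{C\,\Xi}{(D+i)^{1.7}}.$$

Use $\|q_r\|_2^2\le(1+\varepsilon)^3\|q'\|_2^2+(1+1/\varepsilon)\|q''\|_2^2$ and sum over $i$. For $A$ large, this gives
$$c_r\le\frac49\,\frac{(1+\varepsilon)^3}{1-\varepsilon}\log A+\frac{2C_0}\varepsilon+o(1)\le\frac49(1+5\varepsilon)\log A\qquad(r\ge1).$$

*Step 4: telescoping.* Let $r\ge1$ and $\tau_r\le m$. For $A$ large, Lemma 5 and (11) give
$$E[G_r-G_{r+1}\mid\mathcal F_{\tau_r}]\ge\beta G_r^2\big[(1-\varepsilon)\log(\varepsilon A)-\varepsilon\log3-o(1)\big]\ge(1-2\varepsilon)\beta G_r^2\log A .$$
Since $(1-2\varepsilon)(1+10\varepsilon)>1+5\varepsilon$, the terms $r\ge1$ in (12) total at most
$$E\sum_{r\ge1:\ \tau_r\le m}(G_r-G_{r+1})\le G(h)-\frac1{1-\alpha}+o(1).$$
Here we used $G_1\le G(h)+o(1)$. We also used that the first epoch starting after $m$ starts by time $2m$, so its potential is nonnegative.

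The term $r=0$ in (12) is $O(\theta)=o(1)$. ∎

### 4.4 Summing over all trees

**Lemma 9.** For all large $n$, we have $\mathcal Z(d,h)\le G(h)$ for every $d$ and $h$.

*Proof.* Let $\mathcal Z_k$ be the part of the sum with at most $k$ gaps. We prove $\mathcal Z_k\le G$ by induction on $k$. The cases $k=0$ and $d+D>m$ are trivial.

*Clusters and slots.* Given a nonempty sequence, define its *cluster* to be the root together with all gaps joined to it by a path of edges with $\Delta\le D$. Suppose the cluster has $\ell$ gaps. Removing them leaves $\ell+1$ consecutive subsequences, possibly empty, which we call *slots*. An empty slot is a single point.

Let $d^a$ be the largest depth of a cluster gap adjacent to slot $a$. A nonempty slot is a subtree whose parent has depth $d^a$, and all its gaps have depth greater than $d^a+D$. So slot $a$ has a single history $h^a$ of length $\min(d^a+D,m)$.

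Fix the cluster. Condition on the histories $h^a$ and on all variables entering the cluster's coordinates in (10). By the definition of $\bar Y$, each seed involved either belongs to some $h^a$ or to a block strictly inside a cluster gap. Two facts follow.

1. The joint law of the conditioning variables does not depend on the contents of the slots. Indeed, the first level at which two slots are separated is determined by the cluster gaps between them.
2. The slots are conditionally independent. Indeed, a block of level greater than $d^a+D$ that meets slot $a$ cannot cross an adjacent cluster gap, and no cluster coordinate uses its seed.

Up to translation, the conditional density of slot $a$ is the density defining $Q(\cdot\,;d^a,h^a)$.

Regard the product of these densities as an element of the $L^2$ space of slot contents and slot coordinates. Each gap is weighted by $\theta\tilde\nu$, and each slot may hold at most $k-1$ gaps. By induction, the norm of this element is
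$$\prod_a\mathcal Z_{k-1}(d^a,h^a)^{1/2}\le\prod_aG(h^a)^{1/2}.$$
Let $p(y)$ be the density of the cluster's coordinates. By Minkowski's inequality, the sequences with this cluster contribute at most
$$\theta^\ell\int p(y)^2\,\Big(E\Big[\prod_aG(h^a)^{1/2}\,\Big|\,y\Big]\Big)^2dy. \tag{13}$$

*Clusters with one gap.* Integrating (13) over the gap gives at most $\mathcal S$. The extra variable $U'$ in (10) only decreases the norm, since it acts by convolution.

*Larger clusters.* Here (13) is at most $\theta^\ell(4/\delta)^{\ell+1}\|p\|_2^2$. Reveal all seeds, and then reveal the pairs $(U_i,U_i')$ with ancestors first. Each nonroot coordinate has conditional density at most $b(\Delta_i)$, where
$$b(\Delta)=\frac2\varepsilon\quad(\Delta<D_0),\qquad b(\Delta)=\frac2{\varepsilon\Delta^{0.9}}\quad(\Delta\ge D_0).$$
Hence
$$\|p\|_2^2\le\|p_{\rm root}\|_2^2\prod_{i\ne\rm root}b(\Delta_i).$$

By Lemma 6, integrating out a nonroot gap costs a factor of at most
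$$\epsilon_n:=2\theta\sum_{\Delta=0}^Db(\Delta)\le \frac{C(D_0+D^{0.1})}{\log L}=o(1).$$
Integrating out the root costs at most $\mathcal S$, because $G\ge1$. There are at most $4^\ell$ binary tree shapes. Therefore
$$\mathcal Z_k(d,h)\le1+\mathcal S\Big(1+\sum_{\ell\ge2}4^\ell(4/\delta)^{\ell+1}\epsilon_n^{\ell-1}\Big)\le G(h)-\frac\alpha{1-\alpha}+o(1),$$
by Lemma 8. The $o(1)$ term does not depend on $k$, so the induction closes for all large $n$. ∎

A history $h$ of length $D$ has potential $o(\log L)$, by (7). Lemmas 7 and 9 therefore give
$$E(1+\lambda)^{N-1}\le\frac1{1-\alpha}+o(1).$$
The prior does not depend on $\alpha$, which can be taken arbitrarily small. This proves (4).

## 5. Completion of the proofs

Since $e^{c\kappa_n}-1=(c+o(1))\kappa_n$ and $\delta$ was arbitrary, (4) proves Theorem 2 for $c<1$.

For any prior on trails, the mixture likelihood ratio $\mathcal L$ satisfies
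$$E_0\mathcal L^2=Ee^{\mu^2N}.$$
Translate our prior so that it starts at a point of $O_n$. The standard second moment bound gives
$$\mathcal R_n(\mu)\ge1-\tfrac12E_0|\mathcal L-1|\ge1-\tfrac12\big(Ee^{\mu^2N}-1\big)^{1/2}.$$
This proves Theorem 1(b).

Finally, let $c>1$, $\mu^2=c\kappa_n$ and $O_n=\{(0,0)\}$. For the test of Section 2 and any prior, Cauchy–Schwarz gives
$$1-o(1)\le E_0[\mathcal L\,\mathbf 1_{\rm reject}]\le\big(Ee^{\mu^2N}/n\big)^{1/2}.$$
This proves Theorem 2 for $c>1$. ∎
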